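\documentclass{amsart}
\usepackage{amsfonts, amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks

\begin{document}

\title[Spiral blow-up for focusing nonlinear waves]{Spiral blow-up at noncharacteristic points for superconformal focusing nonlinear waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the real focusing wave equation on $\R^{3+1}$, with a power $3<p<5$ between the conformal and the energy-critical exponents.
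For all such $p$ outside a countable set, we construct classical finite-energy solutions that blow up at a noncharacteristic point, at the self-similar rate, but have no limiting profile.
Near the singularity they are invariant under dilations combined with rotations, so they are discretely self-similar without being self-similar.
This is impossible for $p<3$.
The proof glues a large number of boosted self-similar solutions along a circle on the light cone.
It rests on the fact that, above the conformal exponent, some self-similar solutions move against the force applied to them.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the shape of the singularities of real-valued solutions of
\begin{align}
\label{NLW} \Box\phi+|\phi|^{p-1}\phi=0,\qquad \Box:=-\partial_t^2+\Delta_x,
\end{align}
on $\R^{3+1}$, in the \emph{superconformal, energy-subcritical} range $3<p<5$.
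We write
\begin{align*}
f(w):=|w|^{p-1}w,\qquad \beta:=\frac{2}{p-1},\qquad s:=2\beta\in(1,2),\qquad \gamma:=s-1\in(0,1).
\end{align*}
The equation is preserved by the rescalings $\phi_\lambda(t,x):=\lambda^\beta\phi(\lambda t,\lambda x)$.
Its simplest singular solution is $\kappa|t|^{-\beta}$, where $\kappa^{p-1}=\beta(\beta+1)$.
Recall that a point of the blow-up surface, placed at the origin, is \emph{noncharacteristic} if for some $r_0>1$ the solution exists near it in the cone $\{|x|<-r_0t\}$.

Below the conformal exponent $p=3$, there is a general theory of such points.
Merle and Zaag \cite{MZ1} showed that the rescalings $\phi_\lambda$ stay bounded in the local energy norm as $\lambda\to0$.
The Lyapunov functional of Antonini and Merle \cite{AM} then forces every limit of $\phi_\lambda$ to be self-similar inside the light cone.
In one space dimension the limit is always a Lorentz transform of $\pm\kappa|t|^{-\beta}$, see \cite{MZ2}; in higher dimensions this behaviour is stable \cite{MZ3}.
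Alexakis and Shao \cite{AS}, whose work prompted ours, asked how the energy is distributed among the directions that lead to the singularity.
They proved, for subconformal powers, that the energy in a time cone cannot all collect in a thinner one.
We refer to \cite{Z} for a recent survey.

For $p>3$ the functional of \cite{AM} is no longer available.
Upper bounds on the blow-up rate were obtained by Killip, Stovall and Vi\c{s}an \cite{KSV} and by Hamza and Zaag \cite{HZ}; see also \cite{Ka}.
The solution $\kappa|t|^{-\beta}$ remains stable \cite{DS,Os}.
To our knowledge, it has not been decided whether the loss of the Lyapunov functional is a defect of the method, or whether asymptotic self-similarity can really fail.
For the semilinear heat equation it holds in the whole energy-subcritical range \cite{GK,GMS}.

We show that for the wave equation it fails.
Let $R_\theta$ denote the rotation by the angle $\theta$ about the $x^3$-axis, and $\partial_\theta$ its generator.
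Let $B$ be the closed unit ball of $\R^3$, and call $\partial B\cap\{y^3=0\}$ the \emph{equator}.

\begin{definition}
A \emph{spiral solution} is a solution of \eqref{NLW} of the form
\begin{align}
\label{spiral} \phi(t,x)=|t|^{-\beta}\,w\Big(R_{\nu\log|t|}\frac{x}{|t|}\Big),\qquad t<0,\quad |x|\le r_0|t|,
\end{align}
where $r_0>1$, $\nu\neq0$, and $w$ is a real $\mc C^2$-function with $\partial_\theta w\not\equiv0$ on $B$.
\end{definition}

A spiral solution satisfies $\phi_\lambda(t,x)=\phi(t,R_{\nu\log\lambda}x)$.
It is therefore \emph{discretely self-similar}: $\phi_\lambda=\phi$ holds for $\lambda=e^{2\pi/\nu}$, but not for all $\lambda$.

\begin{theorem} \label{thm.main}
There is a countable, relatively closed set $\mc E\subset(3,5)$ with the following property.
If $p\in(3,5)\setminus\mc E$, then for every sufficiently large integer $k$ equation \eqref{NLW} has a spiral solution with
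\begin{align}
\label{sizes} w\circ R_{2\pi/k}=w,\qquad \nu\simeq k^{-3-s},\qquad \max_{\text{equator}}|w|\simeq k^s,\qquad \min_{\text{equator}}|w|\lesssim1.
\end{align}
The implicit constants do not depend on $k$.
\end{theorem}

In particular, the distribution of energy among the directions that end at a blow-up point need not converge:

\begin{corollary} \label{cor.main}
Let $p\in(3,5)\setminus\mc E$.
There are compactly supported data in $H^4\times H^3(\R^3)$ at $t=-1$ whose solution $\phi$ has a noncharacteristic blow-up point at the origin, and such that:
\begin{enumerate}
\item $|\phi|+|t|\,|\nabla_{t,x}\phi|\lesssim|t|^{-\beta}$ in the backward light cone of the origin.
\item No sequence $\phi_{\lambda_n}$ with $\lambda_n\to0$ converges inside this cone to a self-similar function, even in the sense of distributions.
\item For some ball $\mc O$ with closure in the interior of $B$, the quantity
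\begin{align*}
|t|^{s-1}\int_{|t|\mc O}|\phi(t,x)|^{p+1}dx
\end{align*}
is a nonconstant periodic function of $\log|t|$.
\end{enumerate}
\end{corollary}

Spiral solutions are periodic orbits of the flow in similarity variables.
Hence, for these $p$, no time-independent functional can decrease strictly along all nonstationary orbits.
For $p<3$ the functional of \cite{AM} does so, and the lower endpoint in Theorem \ref{thm.main} is thus optimal.

Discrete self-similarity was found numerically in gravitational collapse by Choptuik \cite{Ch}.
For semilinear waves it has been established by Tao \cite{Tao} for supercritical defocusing systems, and by Glogi\'c, Hilditch and Wallauch \cite{GHW} for an equation of wave maps type.
Cadiot, Ionescu and Palasek \cite{CIP} obtained it, with computer assistance, for three real supercritical defocusing equations in dimensions $6$, $7$ and $9$.
We know of no earlier example for the real focusing equation \eqref{NLW}.

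\begin{remark}
The set $\mc E$ comes from two nondegeneracy conditions, which we verify by analytic continuation in $p$.
We expect the conclusion to hold for every $p\in(3,5)$, but we do not prove this.
We do not claim that the solutions are stable, or that the origin is the earliest point of the blow-up surface.
\end{remark}

We build $w$ from the constant $-\kappa$ and many strongly boosted self-similar solutions, concentrated at points of the equator.
This arrangement is modelled on the solutions of the Yamabe equation found by del Pino, Musso, Pacard and Pistoia \cite{dPMPP}, and we borrow their splitting into inner and outer problems.
As in \cite{WY}, the number of pieces is the large parameter.
The new point is to make the configuration turn.
This uses the two results described next.

\subsection{Profiles with negative drag}

The function $|t|^{-\beta}U(x/|t|)$ solves \eqref{NLW} in the light cone exactly when $\mc LU=f(U)$ on $B$.
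Here, with $z:=\sqrt{1-|y|^2}$,
\begin{align*}
\mc Lg&:=(y\cdot\nabla+\beta+1)(y\cdot\nabla+\beta)g-\Delta g\\
&\phantom{:}=-z^{2-s}\operatorname{div}\big[z^{s-2}(\nabla g-(y\cdot\nabla g)y)\big]+\beta(\beta+1)g.
\end{align*}
This operator is symmetric on $\mc C^2(B)$ for the product
\begin{align*}
\la g_1,g_2\ra:=\int_Bg_1g_2\,d\mu,\qquad d\mu:=z^{s-2}dy.
\end{align*}

\begin{definition}
A \emph{profile} is a solution $U$ of $\mc LU=f(U)$ which is a $\mc C^3$-function of $r^2=|y|^2\in[0,1]$ and is positive at $r=1$.
For $e\in\R^3$, the Lorentz boosts generate the following solution of $\mc LZ=f'(U)Z$:
\begin{align*}
Z^e(y):=Y(r)\,\frac{e\cdot y}{r},\qquad Y:=\beta rU-(1-r^2)\partial_rU.
\end{align*}
We call $U$ \emph{nondegenerate} if the $Z^e$ are the only $\eta\in\mc C(B)$ that satisfy
$\la\eta,\mc Lg-f'(U)g\ra=0$ for all $g\in\mc C^2(B)$.
The \emph{drag} of $U$ is
\begin{align}
\label{drag} M(U):=\la Z^e,(2y\cdot\nabla+s+1)Z^e\ra,\qquad |e|=1.
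\end{align}
\end{definition}

Widely separated profiles obey a first-order law of motion, as is known in one dimension from \cite{MZ4,CZ}.
The drag is the ratio of force to velocity in this law.
For $p<3$ an integration by parts shows that it is always positive.

The constant $\kappa$ has $Z^e=\beta\kappa\,e\cdot y$, so $M(\kappa)>0$.
It is also nondegenerate.
Indeed, the $\mu$-orthogonal polynomials of degree $j$ are eigenfunctions of $\mc L$ with eigenvalue $(j+\beta)(j+\beta+1)$, and this equals $f'(\kappa)$ only for $j=1$.

\begin{theorem} \label{thm.profile}
For all but countably many $p\in(3,5)$, there are nondegenerate profiles $U^N$, $N\ge1$, such that $U^N$ has $N$ zeros in $0<r<1$ and
\begin{align*}
U^N(1)\to\infty,\qquad M(U^N)\to-\infty\qquad\text{as }N\to\infty.
\end{align*}
\end{theorem}

Radial self-similar solutions have been studied by ODE methods in several ranges of $p$; see \cite{KW,BMW,BBMW,DD}.
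What we need in addition is nondegeneracy without symmetry, and the sign of the drag.

\subsection{Travelling chains}

When the equator is magnified, the boosted profiles look like charges $m_j>0$ at points $x_j<x_{j+1}$ of a line, $j\in\Z$.
We define the potential at $x_j$, and the tension between $x_j$ and $x_{j+1}$, by
\begin{align*}
\Phi_j:=\sum_{l\ne j}\frac{m_l}{|x_l-x_j|^{s}},\qquad P_j:=\sum_{i\le j<l}\frac{m_im_l}{(x_l-x_i)^{s+1}}.
\end{align*}
The force on the $j$-th charge is then
\begin{align*}
P_j-P_{j-1}=m_j\sum_{l\neq j}\sgn(l-j)\,m_l|x_l-x_j|^{-s-1}.
\end{align*}
A chain has \emph{period} $J$ if $m_j$ and $x_{j+1}-x_j$ are $J$-periodic; we always take $x_0=0$.
Given $Q>0$, we put $q_j:=-Q$ for $j\in J\Z$, and $q_j:=1$ otherwise.
The equations for a chain that travels rigidly with speed $v$ will turn out to be
\begin{align}
\label{chain} \Phi_j-1=0,\qquad m_j^{4/s}(P_j-P_{j-1})-vq_j=0,\qquad 0\le j<J.
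\end{align}

\begin{definition} \label{def.adm}
The pair $(s,Q)$ is \emph{admissible} if there are $J\ge2$, $\varepsilon_0>0$, and a compact set $\mc K$ of triples $(m,x,v)$, with $(m,x)$ of period $J$ and $v>0$, such that the following holds.
Every continuous map $\mc K\to\R^{2J}$ within distance $\varepsilon_0$ of the left-hand side of \eqref{chain} has a zero.
\end{definition}

Note that admissibility is an open condition on $(s,Q)$.

\begin{theorem} \label{thm.chain}
For all $s$ outside a discrete subset of $(1,\infty)$, the pair $(s,Q)$ is admissible whenever $Q$ is sufficiently large.
\end{theorem}

Section \ref{sec:ingredients} turns the problem into an integral equation and proves Theorems \ref{thm.profile} and \ref{thm.chain}.
Section \ref{sec:proofs} contains the gluing argument.

\section{The Main Ingredients} \label{sec:ingredients}

\subsection{The Integral Equation}

The differential equation for $w$ in \eqref{spiral} changes type inside $B$, however small $\nu\ne0$ is.
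We avoid it by working with the retarded potential.
For bounded Borel $F$ on $B$, the retarded potential of $|t|^{-\beta-2}F(R_{\nu\log|t|}x/|t|)$ at the point $(-1,y)$ is
\begin{align}
\label{Knu} K_\nu F(y):=\frac1{4\pi}\int_{\R^3}\tau^{-\beta-2}F\Big(R_{\nu\log\tau}\frac{y+x}{\tau}\Big)\frac{dx}{|x|},\qquad \tau:=1+|x|.
\end{align}
The map $(\nu,F)\mapsto K_\nu F$ is continuous from $\R\times\mc C(B)$ to $\mc C(B)$.
We write $K:=K_0$.
Our task is to solve
\begin{align}
\label{fixed} w=K_\nu f(w).
\end{align}

Lift $y\in B$ to the point $\hat y:=(y,z)$ of the upper unit hemisphere in $\R^4$, and identify $\partial B$ with the boundary of this hemisphere.
The surface measure is $dS=z^{-1}dy$, so that $d\mu=z^\gamma dS$.
For $y,y'\in B$, let
\begin{align*}
\delta:=|(y,z)-(y',z')|,\qquad \delta_+:=|(y,z)-(y',-z')|.
\end{align*}
In \eqref{Knu} we change variables to $y':=(y+x)/\tau$.
Then $\tau$ is the larger root of
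\begin{align*}
(\tau-1)^2-|\tau y'-y|^2=z'^2\tau^2-2(1-y\cdot y')\tau+z^2.
\end{align*}
This root is $(\delta+\delta_+)^2/(4z'^2)$, and the $\tau$-derivative of the quadratic there is $\delta\delta_+$.
Since the retarded kernel is $(2\pi)^{-1}$ times the Dirac mass of this quadratic, we find
\begin{align}
\label{kernel} K_\nu F(y)=\int_BG(y,y')\,F\big(R_{\nu\Lambda(y,y')}y'\big)\,d\mu(y'),
\end{align}
where
\begin{align*}
G:=\frac{1}{2\pi\delta\delta_+}\Big(\frac{\delta+\delta_+}{2}\Big)^{2-s},\qquad \Lambda:=2\log\frac{\delta+\delta_+}{2z'}\ge0.
\end{align*}
Note that $G\simeq\delta^{-1}\delta_+^{-\gamma}$ and $\delta,z'\le\delta_+$.
As $\gamma>0$, it follows for every fixed $n$ that
\begin{align}
\label{Gbound} (1+\Lambda)^nG\,d\mu\lesssim\delta^{-1}dS,\qquad G^2d\mu\lesssim\delta^{-2-\gamma}dS.
\end{align}
We also set $\dot KF(y):=\int G\Lambda F\,d\mu$.

Next, let $\xi=|\xi|\omega$ with $|\xi|<1$, $|\omega|=1$, and let $\lambda:=\sqrt{1-|\xi|^2}$.
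The boost with velocity $\xi$ acts on homogeneous functions of degrees $-\beta$ and $-\beta-2$ by
\begin{align*}
T_\xi g:=a_\xi^\beta\cdot g\circ\pi_\xi,\qquad T'_\xi F:=a_\xi^{\beta+2}\cdot F\circ\pi_\xi.
\end{align*}
Here, with $y_\perp$ the part of $y$ orthogonal to $\omega$,
\begin{align*}
a_\xi(y):=\frac{\lambda}{1-\xi\cdot y},\qquad \pi_\xi(y):=\frac{(y\cdot\omega)\omega-\xi+\lambda y_\perp}{1-\xi\cdot y}.
\end{align*}
We have $T_\xi^{-1}=T_{-\xi}$, $f(T_\xi g)=T_\xi'f(g)$, and $z\circ\pi_\xi=a_\xi z$.

\begin{proposition} \label{prop.K}
Let $F\in\mc C(B)$.
\begin{enumerate}
\item $K$ is symmetric, and is compact from $L^2(\mu)$ to $\mc C(B)$. Also, $\|\partial_\theta KF\|_\infty\lesssim\|F\|_\infty$.
\item $K\mc Lg=g$ for all $g\in\mc C^2(B)$.
\item $KT'_\xi=T_\xi K$, and $\la T_\xi g,T'_\xi F\ra=\la g,F\ra$ for all $g\in\mc C(B)$.
\item $\la1,T'_\xi F\ra=2\pi(2\lambda)^\beta\,[KF(-\omega)+o(1)]$ as $\lambda\to0$.
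\item If $U$ is a profile, $|e|=1$, and $X:=T'_\xi(f'(U)Z^e)$, then $\la X,\dot KX\ra=M(U)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{Gbound} and $\gamma<1$, the map $y\mapsto G(y,\cdot)\in L^2(\mu)$ is continuous.
Together with $|\partial_\theta G|\lesssim G/\delta$, this gives (1).
For (2), apply Kirchhoff's formula to $|t|^{-\beta}g(x/|t|)$ and let the initial time tend to $-\infty$.
Part (3) expresses the Lorentz invariance of the retarded potential and of the hyperbolic volume $z^{-4}dy$.

By (3), we have $\la1,T_\xi'F\ra=\lambda^\beta\int(1+\xi\cdot y)^{-\beta}Fd\mu$.
Since $2\pi G(-\omega,y)=(2+2\omega\cdot y)^{-\beta}$, dominated convergence gives (4).

For (5), let $D$ be the hyperbolic distance, $\cosh D=(1-y\cdot y')/(zz')$, which is invariant under $\pi_\xi$.
Then $(zz')^\beta G$ is a function of $D$, and $\Lambda=D+\log z-\log z'$.
The antisymmetric part of $\Lambda$ does not contribute to $\la X,\dot KX\ra$, so this number does not depend on $\xi$.
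Take $\xi=0$, so that $X=\mc LZ^e$.
Kirchhoff's formula for $|t|^{-\beta}\log|t|\cdot Z^e(x/|t|)$, evaluated at $t=-1$, reads
\begin{align*}
0=\dot K\mc LZ^e-K(2y\cdot\nabla+s+1)Z^e.
\end{align*}
Pairing this with $\mc LZ^e$ and using (2) yields \eqref{drag}.
\end{proof}

\subsection{A Preliminary Estimate}

The next bound allows us to treat the rotation as a perturbation, with no loss of derivatives.

\begin{proposition} \label{prop.nu}
Let $\nu\ne0$, and let $\varpi\in\mc C(B)$ be positive, with
$\varpi(R_\theta y)\le(1+|\theta/\nu|)^4\varpi(y)$ for all $\theta$ and $y$.
If $F\in\mc C(B)$ and $|F|\le\varpi$, then
\begin{align*}
|(K_\nu-K)F(y)|\lesssim|\nu|\int\delta^{-2}\varpi(y')\,dS(y'),
\end{align*}
with a constant depending only on $p$.
\end{proposition}

\begin{proof}
After mollifying, we may assume that $F$ is $\mc C^1$ in $\theta$.
For $|t|\le|\nu|$ we have $|F(R_{t\Lambda}y')|\lesssim(1+\Lambda)^4\varpi(y')$.
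Let $\chi$ be a smooth function of $\delta/|\nu|$, equal to $0$ for $\delta\le8|\nu|$ and to $1$ for $\delta\ge16|\nu|$.
By \eqref{Gbound}, the part of the kernel carrying $1-\chi$ contributes at most a constant times $\int_{\delta\le16|\nu|}\delta^{-1}\varpi\,dS$, which is acceptable.

Write $\partial$ for $\partial_\theta$ in the variable $y'$.
From $|\partial\delta|,|\partial\delta_+|\le1$ and $|\partial^2\delta|,|\partial^2\delta_+|\le2/\delta$, we get
\begin{align*}
|\partial\Lambda|\le2\delta^{-1},\qquad |\partial^2\Lambda|\lesssim\delta^{-2},\qquad |\partial(\chi G)|\lesssim\delta^{-1}G.
\end{align*}
In particular $|t\,\partial\Lambda|\le\frac14$ on $\supp\chi$.
The remaining part of $(K_\nu-K)F(y)$ equals
\begin{align*}
\int_0^\nu\int_B\frac{\chi G\Lambda}{1+t\,\partial\Lambda}\;\partial\big[F(R_{t\Lambda}y')\big]\,d\mu\,dt.
\end{align*}
After an integration by parts, this is at most a constant times $|\nu|\int\delta^{-1}(1+\Lambda)^5G\varpi\,d\mu$.
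We conclude by \eqref{Gbound}.
\end{proof}

\subsection{Proof of Theorem \ref{thm.profile}}

Set $r=1/\cosh\sigma$ and $\psi:=r^\beta U$, so that the light cone is $\sigma=0$ and the axis is $\sigma=\infty$.
The radial equation $\mc LU=f(U)$ becomes
\begin{align}
\label{ode} \psi''+\gamma\coth\sigma\,\psi'+W'(\psi)=0,\qquad W(\psi):=\frac{|\psi|^{p+1}}{p+1}-\frac{\beta(1-\beta)}2\psi^2.
\end{align}
With $\alpha:=\sinh^\gamma\sigma$, this is a first-order system for $(\psi,\alpha\psi')$ whose coefficients $\alpha^{\pm1}$ are integrable at $\sigma=0$.
If $W+C\geq0$, then $\frac12(\alpha\psi')^2+\alpha^2(W(\psi)+C)$ is nondecreasing.
Hence $(\psi,\alpha\psi')$ always extends continuously down to $\sigma=0$.

If $\alpha\psi'$ vanishes at $0$, then in the variable $c=\cosh\sigma$ we have
\begin{align*}
\partial_c\psi=-(c^2-1)^{-\beta}\int_1^c(\tilde c^2-1)^{\beta-1}W'(\psi)\,d\tilde c.
\end{align*}
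So a nontrivial solution with this property has $\psi(0)\ne0$ and is smooth in $r$ near $r=1$.

\subsubsection{Shooting}

For $A>0$, let $U$ be the solution that is regular at $r=0$, with $U(0)=A$.
Let $\Theta(p,A)$ be the value at $\sigma=0$ of the continuous argument of the vector $(-\alpha\psi',\psi)$, normalized to lie in $(0,\frac\pi2)$ for large $\sigma$.
As $\sigma$ decreases, the argument crosses multiples of $\pi$ only upwards.
Fix $N\ge1$.
Then $U$ or $-U$ is a profile with $N$ zeros exactly when $(p,A)$ belongs to
\begin{align*}
\Gamma:=\{(p,A)\in(3,5)\times(0,\infty)\mid\Theta=(N+\tfrac12)\pi\}.
\end{align*}

As $A\to0$, the function $U/A$ tends uniformly to the positive linear solution
\begin{align*}
\frac{(1+r)^{1-\beta}-(1-r)^{1-\beta}}{2(1-\beta)r},
\end{align*}
so $\Theta<\pi$.
As $A\to\infty$, the function $A^{-1}U(A^{-1/\beta}r)$ tends to the regular radial solution of $\Delta u+f(u)=0$, $u(0)=1$.
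For $p<5$ this solution is well known to change sign infinitely often, so $\Theta\to\infty$.
Both limits are locally uniform in $p$.
Thus the projection $\Gamma\to(3,5)$ is proper.

On spherical harmonics of degree $\ell$, the linearized equation reads
\begin{align}
\label{lin} (\alpha\eta')'+\alpha\,[W''(\psi)-\ell(\ell+1)]\,\eta=0.
\end{align}
Let $\eta_\ell$ be its solution with $\eta_\ell\sim r^{\beta+\ell}$ at the axis, and put $\Delta_\ell(p,A):=(\alpha\eta_\ell')(0)$.
Take $\eta$ as in the definition of nondegeneracy.
Each of its harmonic components, multiplied by $r^\beta$, is a multiple of $\eta_\ell$.
It also satisfies $(\alpha\eta')(0)=0$, because the test functions $g$ need not vanish on $\partial B$.
For $\ell=1$ these components give the $Z^e$.
Hence the profile is nondegenerate at all points of
\begin{align*}
\Gamma^*:=\Gamma\cap\{\Delta_\ell\ne0\text{ for all }\ell\ne1\}.
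\end{align*}
Multiplying \eqref{lin} by $\eta_\ell$ and integrating, we see that
\begin{align}
\label{highl} \Delta_\ell\neq0\qquad\text{if}\qquad \ell(\ell+1)>\sup W''(\psi).
\end{align}
So only finitely many $\ell$ matter locally.
Since $\eta_0=\partial_A\psi$, we have $\partial_A\Theta\ne0$ on $\Gamma^*$.

The functions $\Theta$ and $\Delta_\ell$ are real-analytic near $\Gamma$.
To see this, cut $0\le r\le1$ into finitely many pieces.
On a piece where $U\ne0$, the two end pieces included, the equations are Volterra equations that are holomorphic in the unknowns and in $p$.
Across a zero of $\psi$, which is simple, we use $\psi$ as the independent variable on a fixed small interval.
The resulting system for $(\sigma,\psi',\eta,\eta')$ is continuous in $\psi$, and is again holomorphic in the unknowns and in $p$.

Finally, on $\Gamma$ the energy $H:=\frac12\psi'^2+W(\psi)$ obeys $H'=-\gamma\coth\sigma\,\psi'^2$ and tends to $0$ at infinity.
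With $b:=\psi(0)$, which we may take positive, this gives
\begin{align}
\label{energy} 0\le H\le W(b),\qquad |\psi|\le b.
\end{align}

\subsubsection{Nondegeneracy near $p=5$}

We claim that $\Gamma=\Gamma^*$ over some interval $(p_N,5)$.
Consider a sequence in $\Gamma$ with $p\to5$, so that $\gamma\to0$.
If $b\to\infty$, then $b^{-1}\psi(b^{-1/\beta}\sigma)$ tends to a nonzero solution of $u''+u^5=0$, which has more than $N$ simple zeros.
So along a subsequence $b\to b_0$, and $\psi$ tends to a solution of the undamped equation.
If $W(b_0)>0$, this solution again has too many zeros.
By \eqref{energy}, $b_0$ is therefore the positive zero of $W$, that is, $b_0^4=\frac34$.
In particular $-\frac14\le W''(\psi)\le4$ eventually, and \eqref{highl} covers all $\ell\ge2$.

Suppose that $\Delta_0=0$ along the sequence, and let $\eta:=\eta_0/\eta_0(0)$.
By \eqref{lin}, we have $(\eta^2+\eta'^2)'\le3(\eta^2+\eta'^2)$, so $|\eta|\le e^{3\sigma/2}$.
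The Wronskian $\Omega:=\alpha(\eta'\psi'-\eta\psi'')$ vanishes at infinity, and it satisfies
$\Omega'=-\gamma\alpha\eta\psi'/\sinh^2\sigma$.
Since $\psi'$ is uniformly bounded,
\begin{align*}
|\Omega(1)|\lesssim\gamma\int_1^\infty e^{(\gamma-\frac12)\sigma}d\sigma\to0.
\end{align*}
For the limiting equations, however, $\Omega$ is constant and equals $W'(b_0)=b_0/2\ne0$.
This contradiction proves the claim.

\subsubsection{Continuation in $p$}

Let $n(p)$ be the number of points of $\Gamma^*$ above $p$.
For $p\in(p_N,5)$ it is odd, because $\Theta-(N+\frac12)\pi$ has only simple zeros in $A$ and has opposite signs at the two ends.

Consider a small neighbourhood of a point of $\Gamma$.
If $\Theta$ is constant there, it contains no point of $\Gamma^*$.
Otherwise, by Puiseux's theorem, $\Gamma$ consists there of the given point and finitely many analytically parametrized arcs through it, which are disjoint elsewhere.
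On each arc, the product of the relevant $\Delta_\ell$ either vanishes identically or has no zero away from the given point.
Hence an even number of half-arcs of $\Gamma^*$ issue from each point of $\Gamma$.
Along each of them $p$ is strictly monotone, since $\partial_A\Theta\ne0$.

By properness, $n$ is thus finite and constant on a small interval on either side of any $p_0\in(3,5)$, and the two values have the same parity.
So $n(p)$ is odd outside a discrete subset of $(3,5)$.
Discarding these subsets for all $N$, we obtain the nondegenerate profiles $U^N$.

\subsubsection{The sign of the drag}

Now fix $p$, and let $N\to\infty$.
Between two consecutive zeros, $\psi$ crosses one of the two wells $\{W<0\}$, and there $|\psi'|\ge\sqrt{-2W}$ by \eqref{energy}.
Each crossing lowers $H$ by at least a fixed amount.
Thus $W(b)\gtrsim N-1$, and $b=U^N(1)\to\infty$.

As a function of $z$, the profile solves
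\begin{align*}
(1-z^2)U_{zz}+\Big(\frac\gamma z-(\gamma+3)z\Big)U_z-\beta(\beta+1)U+f(U)=0.
\end{align*}
Put $\epsilon:=b^{-1/\beta}$, $z=\epsilon t$, and $U=bV_b(t)$.
Then $V_b$, $V_b'/t$ and $V_b''$ converge locally uniformly on $[0,\infty)$, and the limit $V$ of $V_b$ solves
\begin{align*}
V''+\frac\gamma tV'+f(V)=0,\qquad V(0)=1,\quad V'(0)=0.
\end{align*}
Moreover $Y=br(\beta V_b+tV_b')$.
By \eqref{drag},
\begin{align*}
\frac3{4\pi}M(U)=\int_0^1\big[r\,\partial_r(Y^2)+(s+1)Y^2\big]r^2z^{s-2}dr.
\end{align*}
The region $z\le\epsilon$ contributes $O(b^2\epsilon^{s-2})$.
On $z\ge\epsilon$ we integrate by parts.
This gives a boundary term of the same size, and the term $-(2-s)\int_{z\ge\epsilon}Y^2r^2z^{s-4}dr$.
Since $s<2$, Fatou's lemma yields
\begin{align}
\label{Mlimit} \limsup_{N\to\infty}\frac{3M(U^N)}{4\pi b^2\epsilon^{s-2}}\le C-(2-s)\int_1^\infty(\beta V+tV')^2t^{\gamma-2}dt.
\end{align}
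As $b^2\epsilon^{s-2}\to\infty$, it remains to show that the last integral diverges.

Expanding the square and integrating the cross term by parts, we get
\begin{align*}
\int_1^T(\beta V+tV')^2t^{\gamma-2}dt\ge\int_1^TV'^2t^\gamma dt-\beta V(1)^2.
\end{align*}
Suppose $\int^\infty V'^2t^\gamma dt<\infty$.
The energy $H_V:=\frac12V'^2+\frac1{p+1}|V|^{p+1}$ obeys $H_V'=-\gamma V'^2/t$, so $V$ and its first three derivatives are bounded for $t\ge1$.
As $V'\in L^2$, we get $V',V''\to0$, and then $V\to0$ by the equation.
Therefore $H_V(t)=\gamma\int_t^\infty V'^2\tilde t^{-1}d\tilde t\lesssim t^{-1-\gamma}$.
But $H_V'\ge-2\gamma H_V/t$ gives $H_V\gtrsim t^{-2\gamma}$.
This is a contradiction, since $\gamma<1$, and Theorem \ref{thm.profile} is proved.

\subsection{Proof of Theorem \ref{thm.chain}}

Here $s$ ranges over all of $(1,\infty)$.
Let $g_j:=x_{j+1}-x_j$.
The uniform chain $g\equiv1$, $m\equiv\bar m:=1/(2\zeta(s))$ has $\Phi\equiv1$ and $P\equiv\bar P:=\bar m/2$.
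Near it, the map $(m,g)\mapsto(\Phi,P)$ is analytic on $\ell^\infty(\Z)^2$, jointly with $s$, and it commutes with shifts.

\subsubsection{Potential and tension as coordinates}

The derivative of this map at the uniform chain is a matrix of convolutions with summable kernels.
Set
\begin{align*}
C(\theta):=\sum_{n\ge1}\frac{1-\cos n\theta}{n^{s+2}}.
\end{align*}
The variations $\dot m_j=\bar mu_1e^{ij\theta}$ and $\dot x_j=u_2e^{ij\theta}$ produce
\begin{align*}
\dot\Phi_0=2\bar m\,(C''u_1-isC'u_2),\qquad \dot P_0-\dot P_{-1}=2\bar m^2\,(iC'u_1+(s+1)Cu_2).
\end{align*}
So the determinant of the symbol is a nonzero constant times
\begin{align}
\label{det} \frac{sC'^2-(s+1)CC''}{\sin^2(\theta/2)}=\frac{(s-1)C'^2+(s+1)(C'^2-2CC'')}{2\sin^2(\theta/2)}.
\end{align}
(A quantity of this form appears in the work of Musso and Wei \cite{MW} on the solutions of \cite{dPMPP}.)
As $\theta\to0$, it tends to $2(s-1)\zeta(s)^2>0$.
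The function
\begin{align*}
C''(\theta)=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}\sum_{n\ge1}e^{-nt}\cos n\theta\,dt
\end{align*}
is strictly decreasing on $(0,\pi)$, because the Poisson kernel is.
Since $(C'^2-2CC'')'=-2CC'''$, we conclude that \eqref{det} is positive on $[0,\pi]$.

By Wiener's lemma, the derivative is invertible on $\ell^\infty(\Z)^2$.
Thus $(m,g)$ is an analytic function of $(\Phi,P,s)$, for $(\Phi,P)$ in a small closed ball about $(1,\bar P)$, and this function commutes with shifts.
It is also continuous for pointwise convergence of sequences.
Indeed, the forward map has this property by dominated convergence, and the inverse inherits it by compactness and uniqueness.
We write $\mathsf m(P)$ for the sequence $m$ that corresponds to $(1,P)$.
By scaling,
\begin{align}
\label{constP} P\equiv(1+t)\bar P\qquad\Longrightarrow\qquad\mathsf m(P)\equiv(1+t)^{\frac{s}{s-1}}\bar m.
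\end{align}

\subsubsection{A jump in the tension}

Let $P^\epsilon_j:=(1+\epsilon)\bar P$ for $j<0$, and $P^\epsilon_j:=(1-\epsilon)\bar P$ for $j\ge0$.
For small $\epsilon$, define the analytic function
\begin{align*}
\Psi(\epsilon):=\Big(\frac{\mathsf m_0(P^\epsilon)}{\bar m}\Big)^{4/s}\Big(\frac1{2\epsilon}\int_{-\epsilon}^\epsilon(1+t)^{\frac4{s-1}}dt\Big)^{-1}.
\end{align*}
Let $c(s)$ be the coefficient of $\epsilon^2$ in $\frac s4\log\Psi(\epsilon)$.
It is analytic on $(1,\infty)$, and we claim that $c(s)\to\frac16$ as $s\to\infty$.

The second factor of $\Psi$ contributes $\frac{s(s-5)}{6(s-1)^2}$ to $c(s)$, which tends to $\frac16$.
For the first factor, use the variables $u_j:=g_j^{-s}$.
Uniformly on a complex ball about $(m,u)\equiv(\frac12,1)$, our map converges to
\begin{align*}
\Phi_j=u_jm_{j+1}+u_{j-1}m_{j-1},\qquad P_j=u_jm_jm_{j+1}.
\end{align*}
This limit is biholomorphic there, with $m_j=(P_j+P_{j-1})/\Phi_j$.
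Hence the inverse maps converge on a smaller complex ball.
In particular $\mathsf m_0(P^\epsilon)\to\frac12$, uniformly for small complex $\epsilon$, and the claim follows from Cauchy's estimates.

The zeros of $c$ therefore form a discrete set.
Fix $s$ outside it.
Then we can choose small $0<\epsilon_1<\epsilon_2$, and a number $\Psi_*$ strictly between $\Psi(\epsilon_1)$ and $\Psi(\epsilon_2)$.

\subsubsection{Closing the chain}

Let $Q$ be large and $J:=\lfloor Q/\Psi_*\rfloor$.
Choose $t_\pm>0$ such that $t_-<m_j^{-4/s}<t_+$ throughout our coordinate ball.
Consider the $2J$-dimensional box
\begin{align*}
|\Phi_j-1|\le\epsilon_1\quad(0\le j<J),\qquad t_-\le t_j\le t_+\quad(1\le j<J),\qquad \epsilon_1\le\epsilon\le\epsilon_2.
\end{align*}
To a point of the box we associate
\begin{align*}
v:=\frac{2\epsilon\bar P}{t_1+\dots+t_{J-1}},\qquad P_j:=(1-\epsilon)\bar P+v(t_1+\dots+t_j)\quad(0\le j<J).
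\end{align*}
Extending $\Phi$ and $P$ periodically, we obtain a chain of period $J$.
Let $\mc K$ be the set of the resulting triples $(m,x,v)$.
After dividing the second group of equations by $v$, the left-hand side of \eqref{chain} becomes
\begin{align}
\label{box} \Phi_j-1\quad(0\le j<J),\qquad m_j^{4/s}t_j-1\quad(1\le j<J),\qquad Q-\frac{2\epsilon\bar Pm_0^{4/s}}{v}.
\end{align}
Each of the first $2J-1$ components is negative on the corresponding lower face of the box and positive on the upper one.

Suppose these $2J-1$ components vanish, that $\epsilon=\epsilon_i$, and that $Q\to\infty$.
Apart from the jumps, the increments of $P$ are $O(1/J)$.
Continuity for pointwise convergence shows that $m_0\to\mathsf m_0(P^\epsilon)$.
It also shows that $m_j$ is given by \eqref{constP} with $(1+t)\bar P=P_j$, up to an error $o(1)$, uniformly for $\sqrt J\le j\le J-\sqrt J$.
Consequently,
\begin{align*}
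(J-1)v=\sum_{j=1}^{J-1}m_j^{4/s}(P_j-P_{j-1})\longrightarrow\bar m^{4/s}\bar P\int_{-\epsilon}^{\epsilon}(1+t)^{\frac4{s-1}}dt.
\end{align*}
The last component of \eqref{box} is then $J\,[\Psi_*-\Psi(\epsilon_i)+o(1)]$, which has opposite signs for $i=1$ and $i=2$.

For large $Q$, we can therefore deform the last component linearly to one of $\pm(2\epsilon-\epsilon_1-\epsilon_2)$, and then the other components to the centred coordinates of the box.
No zero meets the boundary during this homotopy.
So \eqref{box} has Brouwer degree $\pm1$, as does every continuous map sufficiently close to it.
This proves Theorem \ref{thm.chain}.

\section{Proofs of the Main Results} \label{sec:proofs}

\subsection{Proof of Theorem \ref{thm.main}}

Call $p$ \emph{good} if, for some $N$, a point of $\Gamma^*$ above $p$ gives a profile $U^*$ for which
\begin{align*}
Q:=-\frac{M(U^*)}{M(\kappa)}\Big(\frac{U^*(1)}{\kappa}\Big)^{4/s}
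\end{align*}
is positive and $(s,Q)$ is admissible.
By Theorems \ref{thm.profile} and \ref{thm.chain}, all but countably many $p$ are good.
The good exponents form an open set, since $\Gamma^*$ is locally a graph over $p$.
We let $\mc E$ be its complement.

Fix a good $p$, with $U^*$, $J$ and $\mc K$ as above.
From now on $k\to\infty$, and all estimates are uniform in $(m,x,v)\in\mc K$.

\subsubsection{The approximate solution}

Let $U^{(j)}:=U^*$ for $j\in J\Z$, and $U^{(j)}:=\kappa$ otherwise.
Write $b_j:=U^{(j)}(1)$ and $M_j:=M(U^{(j)})$, so that
\begin{align}
\label{qj} q_j=\frac{M_j}{M(\kappa)}\Big(\frac{b_j}{\kappa}\Big)^{4/s}.
\end{align}
For $j\in\Z/kJ\Z$, define $h\simeq k^{-1}$, $\omega_j$, $\lambda_j\simeq h^2$ and $\nu\simeq h^{3+s}$ by
\begin{align}
\label{param} h:=\frac{2\pi}{kx_J},\quad \omega_j:=R_{hx_j}(1,0,0),\quad b_j(2\lambda_j)^\beta=\kappa m_jh^s,\quad \nu:=\frac{\pi s\kappa^2}{2M(\kappa)}h^{3+s}v.
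\end{align}
Put $\xi_j:=(1-\lambda_j^2)^{1/2}\omega_j$ and $U_j:=T_{\xi_j}U^{(j)}$; then $U_j=Kf(U_j)$.
Our approximate solution is $-\kappa+\sum_jU_j$.

We use the weights
\begin{align*}
\rho_j:=1+h^{-2}|\hat y-\omega_j|,\qquad \Pi_j:=(h\rho_j)^{-s},\qquad \Pi:=\sum_j\Pi_j,\qquad \varpi:=1+\sum_j\Pi_j^{p-1}.
\end{align*}
Note that $\Pi_j^{p-1}=(h\rho_j)^{-4}$.
The set $\{|\hat y-\omega_j|\le t\}$ has $\mu$-measure $O(t^{s+2})$.
Since $1<s<2$, it follows that
\begin{align}
\label{integrals} \int\Pi_j^{p-1}d\mu\lesssim h^{2s},\qquad \int\rho_j\Pi_j^pd\mu\lesssim h^s,\qquad \|\Pi\|_{L^2(\mu)}\lesssim kh^s\lesssim h^\gamma.
\end{align}

Next, $a_{\xi_j}\simeq(h\rho_j)^{-2}$, and $U_j$ equals $a_{\xi_j}^\beta$ times a $\mc C^3$-function of $a_{\xi_j}^2z^2\lesssim\rho_j^{-2}$ whose value at $0$ is $b_j$.
Hence
\begin{align}
\label{Ubound} |\partial_\theta^iU_j|\lesssim(h^2\rho_j)^{-i}\Pi_j,\qquad i=0,1,2.
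\end{align}
Where $\rho_j\to\infty$, we have $U_j=\kappa m_jh^s|\hat y-\omega_j|^{-s}+o(\Pi_j)$, and likewise for the first $\theta$-derivative.
We sum these expansions, using \eqref{Ubound} and $s>1$ to control the tails.
This gives, uniformly on $\{\rho_j\le h^{-1/2}\}$,
\begin{align}
\label{field} \sum_{l\ne j}U_l=\kappa\Phi_j+o(1),\qquad hm_j\sum_{l\ne j}\partial_\theta U_l=s\kappa(P_j-P_{j-1})+o(1).
\end{align}

Fix cutoffs $\chi_j:=\chi(|\hat y-\omega_j|/h)$, where $\chi$ is smooth, equals $1$ near $0$, and has small support.
Their supports are then disjoint, and on $\supp\chi_j$ we have $\Pi_j\gtrsim1$ and $\sum_{l\ne j}\Pi_l\lesssim1$.
Everywhere, $\Pi\lesssim1+\max_j\Pi_j$.

Since $|\nu|\le h^2$, Proposition \ref{prop.nu} applies to the weights $\Pi_j^{p-1}$ and $\varpi$.
We have $\int\delta^{-2}\rho_j^{-4}dS\lesssim h^2\rho_j^{-2}$ and $\sum_j\rho_j^{-2}\lesssim1$.
Therefore
\begin{align}
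\label{rot1} |F|\le\Pi_j^{p-1}\quad&\Longrightarrow\quad|(K_\nu-K)F|\lesssim h^{1+s}\rho_j^{-2},\\
\label{rot2} |F|\le\varpi\quad&\Longrightarrow\quad|(K_\nu-K)F|\lesssim h^{1+s}.
\end{align}

\subsubsection{The linear problems}

All functions below are continuous and even in $y^3$.
With $Z^e$ associated to $U^{(j)}$, and $\omega_j^\perp:=R_{\pi/2}\omega_j$, we set
\begin{align*}
Z_j^0:=T_{\xi_j}Z^{-\omega_j},\qquad Z_j^1:=T_{\xi_j}Z^{\omega_j^\perp},\qquad X_j^i:=f'(U_j)Z_j^i.
\end{align*}
Then $|Z_j^i|\lesssim\Pi_j$ and $|X_j^i|\lesssim\Pi_j^p$.
Differentiating $U_j$ shows that
\begin{align}
\label{Z1} Z_j^1=-\frac{\lambda_j}{|\xi_j|}\partial_\theta U_j,\qquad X_j^1=-\frac{\lambda_j}{|\xi_j|}\partial_\theta f(U_j).
\end{align}

\begin{proposition} \label{prop.inner}
For each $E$ there are unique $\varphi$, $c_0$, $c_1$ such that
\begin{align*}
\varphi=K[f'(U_j)\varphi+E]+c_0Z_j^0+c_1Z_j^1,\qquad \la\varphi,X_j^0\ra=\la\varphi,X_j^1\ra=0.
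\end{align*}
Both $c_i$ vanish if $\la Z_j^0,E\ra=\la Z_j^1,E\ra=0$.
If $|E|\le\Pi_j^{p-1}$, then $|\varphi|\lesssim\rho_j^{-s}$.
\end{proposition}

\begin{proof}
Write $U=U^{(j)}$, $\varphi=T_{\xi_j}\tilde\varphi$ and $E=T'_{\xi_j}\tilde E$.
By Proposition \ref{prop.K}, the operator $I-Kf'(U)$ is Fredholm of index zero on $\mc C(B)$.
By nondegeneracy its kernel is $\{Z^e\}$.
Its range is therefore the annihilator of $\{f'(U)Z^e\}$, which is a complement of the kernel because $f'(U)>0$ almost everywhere.
This gives the first two assertions, as well as $\|\tilde\varphi\|_\infty\lesssim\|\tilde E\|_{L^2(\mu)}$.
If $|E|\le\Pi_j^{p-1}$, then by Proposition \ref{prop.K}(3) and \eqref{integrals},
\begin{align*}
\|\tilde E\|_{L^2(\mu)}^2=\int a_{\xi_j}^{-2}E^2d\mu\lesssim\int\Pi_j^{p-1}d\mu\lesssim h^{2s}.
\end{align*}
Thus $|\varphi|\lesssim h^s\Pi_j=\rho_j^{-s}$.
\end{proof}

Functions that are even in $y^3$ and invariant under $R_{2\pi/k}$ are orthogonal to all linear functions.
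Since $\kappa$ is nondegenerate, $I-f'(\kappa)K$ is invertible on this subspace of $\mc C(B)$, with a bound independent of $k$.

\subsubsection{The nonlinear problem}

We look for $w$ in the form
\begin{align*}
w=-\kappa+\varphi_*+\sum_j(U_j+\varphi_j),
\end{align*}
where $\varphi_*\circ R_{2\pi/k}=\varphi_*$ and $\varphi_{j+J}\circ R_{2\pi/k}=\varphi_j$.
Define
\begin{align*}
E_j&:=\chi_j\,[f(w)-f(U_j)-f'(U_j)\varphi_j],\\
E_*&:=\Big(1-\sum_j\chi_j\Big)f(w)+f(\kappa)-f'(\kappa)\varphi_*-\sum_j(1-\chi_j)[f(U_j)+f'(U_j)\varphi_j].
\end{align*}
We will solve the system
\begin{align}
\label{inner} \varphi_j&=K[f'(U_j)\varphi_j+E_j]+c_{j0}Z_j^0+c_{j1}Z_j^1,\qquad\la\varphi_j,X_j^i\ra=0,\\
\label{outer} \varphi_*&=K[f'(\kappa)\varphi_*+E_*]+(K_\nu-K)f(w).
\end{align}
Adding these equations gives $w=K_\nu f(w)+\sum c_{ji}Z_j^i$.

For given $\varphi=(\varphi_*,(\varphi_j))$, we compute $E_j$, $E_*$ and $f(w)$, and then solve the linear problems above.
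We claim that the resulting map is a contraction on a ball of some fixed radius $C_0$ in the norm
\begin{align*}
\|\varphi\|:=\max\Big(h^{-\gamma/2}\|\varphi_*\|_\infty,\ \max_j\|\rho_j^s\varphi_j\|_\infty\Big).
\end{align*}
In proving this, the implicit constants do not depend on $C_0$, provided $h$ is small in terms of $C_0$.

Let $\|\varphi\|\le C_0$, so that $|\varphi_j|\le C_0h^s\Pi_j\le C_0$.
On $\supp\chi_j$, the function
\begin{align*}
w_j:=w-U_j-\varphi_j=-\kappa+\varphi_*+\sum_{l\ne j}(U_l+\varphi_l)
\end{align*}
is $O(1)$.
By Taylor's formula,
\begin{align}
\label{taylor} |E_j-\chi_jf'(U_j)w_j|\lesssim\chi_j\Pi_j^{p-2}(1+\varphi_j^2).
\end{align}
In particular $|E_j|\lesssim\Pi_j^{p-1}$.
Next, $E_*$ is bounded on the supports of the cutoffs, where $\Pi\gtrsim1$; elsewhere we expand $f$ about $-\kappa$.
This gives
\begin{align}
\label{Estar} |E_*|\lesssim\min(1,\Pi)+\varphi_*^2.
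\end{align}
Finally $|f(w)|\lesssim h^{-s}\varpi$, so $|(K_\nu-K)f(w)|\lesssim h$ by \eqref{rot2}.
By Proposition \ref{prop.inner}, the new $\varphi_j$ are $O(\rho_j^{-s})$.
By Proposition \ref{prop.K}(1) and \eqref{integrals}, the new $\varphi_*$ is $O((1+C_0^2)h^\gamma)$.
The ball is therefore preserved if $C_0$ is large and $h$ is small.

For two points of the ball at distance $\epsilon$, we denote differences by $[\,\cdot\,]$.
The same expansions give
\begin{align*}
|[E_j]|&\lesssim\epsilon\,\big(h^{\gamma/2}+(1+C_0)h^s\big)\Pi_j^{p-1},\\
|[E_*]|&\lesssim\epsilon\,h^{\gamma/2}\big(\Pi+C_0h^{\gamma/2}\big),\qquad |[f(w)]|\lesssim\epsilon\,\varpi.
\end{align*}
So the Lipschitz constant of the map is $o(1)$, and the claim follows.

We obtain a solution of \eqref{inner}--\eqref{outer} with $\|\varphi\|\lesssim1$.
For fixed $k$ it depends continuously on $(m,x,v)$, being the fixed point of a continuous family of contractions.

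\subsubsection{The reduced equations}

It remains to make all $\la Z_j^i,E_j\ra$ vanish; by symmetry, it suffices to do so for $0\le j<J$.
From \eqref{taylor}, \eqref{integrals} and $s>1$, we have
\begin{align}
\label{proj} \la Z_j^i,E_j\ra=\la\chi_jX_j^i,w_j\ra+O(h^{2s}),\qquad h^{2s}=o(h^{1+s}).
\end{align}
By \eqref{integrals}, both $|X_j^i|$ and $|f(U_j)|$ have $\mu$-integral $O(h^s)$, of which only $o(h^s)$ comes from $\{\rho_j>h^{-1/2}\}$.
Proposition \ref{prop.K}(4) and \eqref{param} give
\begin{align}
\label{mass} \la1,f(U_j)\ra=2\pi\kappa m_jh^s(1+o(1)),\qquad \la1,X_j^0\ra=2\pi\beta\kappa m_jh^s(1+o(1)).
\end{align}
For $i=0$, the first part of \eqref{field} now yields
\begin{align}
\label{red0} \la Z_j^0,E_j\ra=2\pi\beta\kappa^2m_jh^s\,[\Phi_j-1+o(1)].
\end{align}

For $i=1$ we need one more order.
Using \eqref{outer}, we write
\begin{align*}
w_j=\Big(-\kappa+K[f'(\kappa)\varphi_*+E_*]\Big)+\sum_{l\ne j}\varphi_l+\sum_{l\ne j}U_l+(K_\nu-K)f(w),
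\end{align*}
and we pair each of the four terms with $\chi_jX_j^1$.

The first term has a bounded $\theta$-derivative, by \eqref{Estar} and Proposition \ref{prop.K}(1).
The function $\chi_jX_j^1$ is odd under reflection in the plane spanned by $\omega_j$ and the $y^3$-axis.
So this term contributes $O(h^2\int\rho_j\Pi_j^pd\mu)=O(h^{2+s})$.

The second term is $O(h^s)$ on $\supp\chi_j$, and it contributes $O(h^{2s})$.

For the third term we use \eqref{Z1} and integrate by parts.
The function $\partial_\theta(\chi_j\sum_{l\ne j}U_l)$ is $O(h^{-1})$.
So \eqref{field} and \eqref{mass} give
\begin{align}
\label{force} \Big\la\chi_jX_j^1,\sum_{l\ne j}U_l\Big\ra=2\pi s\kappa^2\lambda_jh^{s-1}(P_j-P_{j-1})+o(h^{1+s}).
\end{align}

For the fourth term, note that $f(w)=\sum_lf(U_l)+O(\varpi)$.
By \eqref{rot1}, we have $|(K_\nu-K)f(U_l)|\lesssim h\rho_l^{-2}$, while $\sum_{l\ne j}\rho_l^{-2}\lesssim h^2$ on $\supp\chi_j$.
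Together with \eqref{rot2}, this gives
\begin{align*}
\la\chi_jX_j^1,(K_\nu-K)f(w)\ra=\la X_j^1,(K_\nu-K)f(U_j)\ra+o(h^{1+s}).
\end{align*}
By \eqref{Ubound}, $|\partial_\theta^2f(U_j)|\lesssim h^{-4-s}\Pi_j^{p-1}$.
Taylor's formula in \eqref{kernel}, with \eqref{Gbound}, then shows that
\begin{align*}
|(K_\nu-K-\nu\dot K\partial_\theta)f(U_j)|\lesssim\nu^2h^{-4-s}\int\delta^{-1}\Pi_j^{p-1}dS\lesssim h^{2+s}.
\end{align*}
By \eqref{Z1} and Proposition \ref{prop.K}(5), we conclude that
\begin{align}
\label{friction} \la\chi_jX_j^1,(K_\nu-K)f(w)\ra=-\frac{\nu}{\lambda_j}M_j+o(h^{1+s}).
\end{align}

From \eqref{param} we have $\lambda_j^2=\frac14h^4(\kappa m_j/b_j)^{4/s}$.
Combining \eqref{proj}, \eqref{force} and \eqref{friction}, and recalling \eqref{qj} and the choice of $\nu$, we arrive at
\begin{align}
\label{red1} \la Z_j^1,E_j\ra=2\pi s\kappa^2\lambda_jh^{s-1}m_j^{-4/s}\,\big[m_j^{4/s}(P_j-P_{j-1})-vq_j+o(1)\big].
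\end{align}

The brackets in \eqref{red0} and \eqref{red1} are continuous on $\mc K$, and they converge uniformly to the left-hand side of \eqref{chain}.
By Definition \ref{def.adm}, they have a common zero for every large $k$.
At this zero all $c_{ji}$ vanish, and $w\in\mc C(B)$ solves \eqref{fixed}.
Moreover $w(\omega_j)=U_j(\omega_j)+O(1)\simeq h^{-s}$, while $w=O(1)$ on the equator midway between $\omega_j$ and $\omega_{j+1}$.
This proves \eqref{sizes}, and it shows that $\partial_\theta w\not\equiv0$.

\subsubsection{Crossing the light cone}

Now fix $k$.
For $r_0>1$, formula \eqref{Knu} also defines $K_\nu$ on bounded Borel functions on $\{|y|\le r_0\}$, and the values of $K_\nu F$ on $B$ depend only on $F|_B$.
Let $\mc A:=\{1<|y|\le r_0\}$.
If $|y|=1$ and $x$ is not parallel to $y$, then $|y+x|<1+|x|$.
By rotational symmetry and dominated convergence,
\begin{align*}
\sup_{\mc A}K_\nu\mathbf 1_{\mc A}\to0\qquad\text{as }r_0\to1.
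\end{align*}
For $r_0$ close to $1$, a contraction argument on $\mc A$ therefore extends $w$ to a bounded solution of \eqref{fixed} on $\{|y|\le r_0\}$.

Define $\phi$ by \eqref{spiral}.
By scaling and rotation, $\phi$ is the retarded potential of $f(\phi)$ throughout the cone $\mc C:=\{|x|<-r_0t\}$.
In particular, it solves \eqref{NLW} there in the sense of distributions.

Suppose that $w\in H^j(|y|<r_0)$ for some $0\le j\le3$.
Since $w$ is bounded and $f\in\mc C^3$, also $f(w)\in H^j$.
Hence the $j$-th spatial derivatives of $f(\phi)$ have $L^2$-norm $O(|t|^{-\beta-\frac12-j})$ on the time slices of $\mc C$.
This is integrable at $t=-\infty$, because $\beta>\frac12$.
The cone $\mc C$ contains the past of each of its points, so the energy inequality gives $w\in H^{j+1}$.
Starting from $j=0$, we reach $w\in H^4\subset\mc C^2$.
Thus $\phi$ is a spiral solution, and Theorem \ref{thm.main} is proved.

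\subsection{Proof of Corollary \ref{cor.main}}

The Cauchy data at $t=-1$ of the spiral solution just constructed lie in $H^4\times H^3(|x|<r_0)$.
We extend them to compactly supported data on $\R^3$.
By finite speed of propagation, their maximal development contains $\mc C\cap\{t\ge-1\}$, and it agrees there with \eqref{spiral}.
This gives (1).

The $L^2$-norm of $\nabla_x\phi(t)$ on $\{|x|<|t|\}$ is a positive multiple of $|t|^{\frac12-\beta}$, which is unbounded.
So the origin lies on the blow-up surface, and it is noncharacteristic because $r_0>1$.

Inside the cone we have $\phi_\lambda(t,x)=\phi(t,R_{\nu\log\lambda}x)$.
Every limit of rescalings is thus a rotated copy of \eqref{spiral}, and none of these is self-similar.
This proves (2).

Finally, the quantity in (3) equals $\int_{\mc O}|w(R_{\nu\log|t|}y)|^{p+1}dy$, which is periodic in $\log|t|$.
By \eqref{sizes} and the continuity of $w$, it is nonconstant when $\mc O$ is a small ball close to $\omega_0$.

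\end{document}
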